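# The triangle condition on spread-out and high-girth transitive graphs of dimension greater than six

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an absolute constant $N$ with the following property. Let $G$ be any transitive graph whose volume growth has dimension greater than six. Then critical percolation satisfies the triangle condition on the spread-out version of $G$ of any range at least $N$, and on $G$ itself if its girth is at least $N$. In particular, every finitely generated group that is not virtually nilpotent of growth degree at most six has a Cayley graph with mean-field critical exponents. We also find a critical regime with clusters of size $n^{2/3}$ on finite transitive expanders of large constant girth or degree. The proof perturbs around non-backtracking walk, following Fitzner and van der Hofstad, and replaces Fourier analysis by an operator Riccati inequality.

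## 1. Introduction

Let $G=(V,E)$ be a connected, locally finite, vertex-transitive simple graph with degree $\Delta$, root $o$ and $n=|V|\le\infty$. Consider Bernoulli bond percolation with parameter $p$, and let $\mathcal C(x)$ be the cluster of $x$. Put
$$T(x,y)=\mathbb P_p(x\leftrightarrow y),\qquad \chi(p)=\sum_xT(o,x),\qquad \nabla(p)=T^3(o,o).$$
For infinite $G$, the *triangle condition* is $\nabla(p_c)<\infty$. It implies the mean-field behaviour [AN, BA, H2, H3]
$$\chi(p_c-\epsilon)\asymp\epsilon^{-1},\qquad \mathbb P_{p_c}(|\mathcal C(o)|\ge k)\asymp k^{-1/2},\qquad \mathbb P_{p_c+\epsilon}(|\mathcal C(o)|=\infty)\asymp\epsilon. \tag{1}$$

Let $\mathrm{vol}(k)$ be the size of a ball of radius $k$. We say that $G$ has *dimension greater than six* if $\limsup_k \mathrm{vol}(k)/k^6=\infty$. This includes all graphs of superpolynomial growth. A folk conjecture, recorded by Kozma [Ko], says that the triangle condition holds whenever its random walk analogue does, that is, in dimension greater than six.

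### Previous results

- **Euclidean lattices.** Hara and Slade [HS] proved the triangle condition on sufficiently spread-out $\mathbb Z^d$ for $d>6$. Fitzner and van der Hofstad [FH1, FH2] proved it for the nearest-neighbour model with $d\ge11$. The 2026 approaches of Duminil-Copin, Markar, Panis and Slade [DMPS] and of Blanc-Renaudie [Bl] also concern $\mathbb Z^d$.
- **Nonamenable graphs.** Known cases include highly nonamenable graphs [Sc], hyperbolic graphs [H1] and nonunimodular graphs [H2]. Nachmias and Peres [NP] treated graphs with spectral radius $\rho<1$ and girth at least a threshold that diverges as $\rho\uparrow1$.
- **Other amenable graphs.** Spanos and Tointon [ST] found the asymptotic value of $p_c$ for spread-out graphs of polynomial growth. To my knowledge, the triangle condition was not known for any Cayley graph of an amenable group that is not virtually abelian. Implementing the lace expansion in non-Euclidean settings is mentioned as a problem in [H3].
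- **Finite graphs.** The critical cluster size $n^{2/3}$ is known for high-dimensional tori [BCHSS]. For bounded-degree transitive expanders, Nachmias' criterion [Na] requires girth of order $\log n$.

### New results

Let $G^{(R)}$ be the graph on $V$ in which distinct vertices are adjacent if their distance in $G$ is at most $R$.

**Theorem 1.** *There is an absolute constant $N$ such that the following holds for every transitive graph $G$ of dimension greater than six.*

*(a) For every $R\ge N$, the graph $G^{(R)}$ satisfies the triangle condition, and hence (1).*

*(b) If $G$ has girth at least $N$, then $G$ itself satisfies the triangle condition, and hence (1).*

Part (a) settles the spread-out form of the conjecture, with a range that does not depend on the graph. It applies to all nilpotent groups of growth degree at least seven, to lamplighter groups and to groups of intermediate growth. By Gromov's theorem it gives the statement on groups in the abstract.

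Part (b) removes the nonamenability assumption from the triangle condition of [NP] for transitive graphs. It applies, for example, to the standard Cayley graphs of free nilpotent groups of large class.

Both parts follow from a general criterion. Let $A$ be the adjacency matrix, and put
$$D=A/\Delta,\qquad L=I-D,\qquad q_r=e^{-rL}(o,o).$$
We set $1/n=0$ for infinite graphs.

**Theorem 2.** *For all $\alpha>3$ and $B\ge1$ there are $M,C_*<\infty$ and $\lambda>0$ with the following property. Let $G$ be unimodular and transitive, with $\Delta\ge3$. Suppose that its degree or its girth is at least $M$, and that*
$$q_r\le B\,(r^{-\alpha}+1/n)\qquad\text{for all }r>0. \tag{2}$$
*Then every $p$ with $\chi(p)<\infty$ and $\chi(p)\le\lambda n^{1/3}$ satisfies*
$$p<2/\Delta,\qquad \tfrac14\Delta\chi^2\le \frac{d\chi}{dp}\le\Delta\chi^2,\qquad \nabla(p)\le C_*.$$
*In particular, $\nabla(p_c)\le C_*$ if $G$ is infinite.*

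**Theorem 3.** *Take finite graphs satisfying the hypotheses of Theorem 2, with $\alpha,B$ fixed and $n\to\infty$. Define $p_*$ by $\chi(p_*)=\lambda n^{1/3}$. Let $\mathcal C_1$ be a largest cluster at $p=p_*(1+a_nn^{-1/3})$.*

- *If $a_n$ is bounded, then $n^{-2/3}|\mathcal C_1|$ and its reciprocal are tight.*
- *If $a_n\to-\infty$, then $n^{-2/3}|\mathcal C_1|\to0$ in probability.*

A finite transitive graph with spectral gap $\gamma$ has $q_r\le e^{-\gamma r}+1/n$. So Theorem 3 covers all transitive expanders whose girth or degree exceeds a constant depending only on $\gamma$.

We do not prove the folk conjecture for arbitrary generating sets, which would include nearest-neighbour $\mathbb Z^7$. We also do not obtain pointwise two-point asymptotics, or treat $a_n\to+\infty$ in Theorem 3.

### Method

The starting point is the key idea of [FH1]. One relates the two-point function to the version that avoids a given step, inverts this relation exactly as for non-backtracking walk, and controls the remainder by a bootstrap. Then only true cycles contribute to the error. This is what makes the argument work even in degree three.

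Instead of a full expansion we use differential inequalities of Aizenman–Newman type. As in [DMPS], we accept a small loss in an exponent, and as in [Bl], we measure errors by the square diagram. The new steps are Lemmas 4 and 5, which control the spectrum of $T$ although the operators involved do not commute.

## 2. Preliminaries

We use the Harris and BK inequalities, Russo's formula [Gr], and the tree-graph inequality [AN]
$$\mathbb P(x\leftrightarrow y\leftrightarrow z)\le\sum_wT(x,w)T(y,w)T(z,w).$$
On infinite transitive graphs, $\chi(p)<\infty$ exactly when $p<p_c$ [DT].

Throughout, $\chi(p)<\infty$. Cluster sizes then have exponential tails [AN]. By the standard argument [Gr, §6.4], the two-point functions below are $C^1$ in $p$ for the norm $\sup_x\sum_y|\cdot|$, and Russo's formula applies to them. A prime denotes $d/dp$. The letters $c,C$ denote positive absolute constants.

**The trace.** Unimodularity means that some transitive group $\Gamma$ of automorphisms satisfies the mass transport principle: $\sum_xY(o,x)=\sum_xY(x,o)$ for all $\Gamma$-invariant $Y\ge0$. Finite, amenable and Cayley transitive graphs are unimodular [LP, Ch. 8].

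Let $\mathfrak A$ be the algebra of bounded operators on real $\ell^2(V)$ that commute with $\Gamma$. Put $\operatorname{tr}Y=Y(o,o)$ and $\|Y\|_2^2=\operatorname{tr}Y^*Y$. By mass transport, $\operatorname{tr}XY=\operatorname{tr}YX$. Hence every row and column of $Y$ has $\ell^2$ norm $\|Y\|_2$, and $\|XYZ\|_2\le\|X\|\|Y\|_2\|Z\|$.

We write $\le$ for the entrywise order, $\preceq$ for the order of quadratic forms, and $\odot$ for the entrywise product. The matrix $T$ is an average of block matrices of ones and has row sums $\chi$. Thus $0\preceq T\preceq\chi I$.

Let $Q=\operatorname{tr}T^4$. Then
$$Y(x,y)\le Q\quad\text{for every product $Y$ of $T$'s and $D$'s with exactly four $T$'s.} \tag{3}$$
Indeed, $\|TD^jT\|_2^2=\operatorname{tr}(D^jT^2D^jT^2)\le\|T^2\|_2^2=Q$. Split $Y$ into two factors with two $T$'s each and apply Cauchy–Schwarz.

**Dirichlet forms.** For an invariant kernel $Y\ge0$ with finite *mass* $|Y|=\sum_xY(o,x)$, put
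$$\mathcal E_Y(f)=\tfrac12\sum_{x,y}Y(x,y)(f(x)-f(y))^2=|Y|\,\|f\|^2-\langle f,Yf\rangle .$$
This is entrywise increasing in $Y$ and at most $2|Y|\|f\|^2$. Also $\mathcal E_D(f)=\langle f,Lf\rangle$. Telescoping and Cauchy–Schwarz give
$$\mathcal E_{Y_1\cdots Y_k}\le k\sum_{i=1}^k\Big(\prod_{j\ne i}|Y_j|\Big)\mathcal E_{Y_i}. \tag{4}$$

**The error kernel.** For a directed edge $e=(u,v)$, let $\mathbb P^e$ and $T^e$ refer to percolation with the edge $\{u,v\}$ deleted. Define
$$t=\max_{e=(u,v)}(T^e)^3(u,v),\qquad H(w,z)=\frac1\Delta\sum_{e=(u,v)}T^e(u,w)\,T^e(w,z)\,T^e(z,v).$$
The kernel $H$ is symmetric and invariant, and mass transport gives $|H|\le t$. Finally, set
$$U=I-T/\chi,\qquad W=|H|\,I-H .$$
Then $\mathcal E_T(f)=\chi\langle f,Uf\rangle$ and $\mathcal E_H(f)=\langle f,Wf\rangle$. Moreover $0\preceq U\preceq I$ and $0\preceq W\preceq2tI$.

## 3. The non-backtracking differential inequality

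Define
$$\kappa=\frac{\Delta}{(1+p)^2},\qquad K=\frac{(1+p^2)A-2p\Delta I}{(1-p^2)^2}=\kappa I-\frac{\Delta(1+p^2)}{(1-p^2)^2}L .$$

**Lemma 1.** *For $p<1$, the kernel $TKT$ is nonnegative, and*
$$TKT-\Delta\,THT\le T'\le\Delta\,TDT,\qquad (\kappa-\Delta t)\chi^2\le\chi'\le\kappa(1+t)^2\chi^2 .$$
*Also $(T^e)'\le\Delta\,TDT$ for every $e$.*

*Proof.* Let $e=(u,v)$ and $c_e(x)=\mathbb P^e(x\leftrightarrow u,\ x\leftrightarrow v)$. Distinguishing whether $e$ is needed to connect $x$ to $u$ gives
$$T(x,u)=T^e(x,u)+p\,T^e(x,v)-p\,c_e(x).$$
This is our version of the second NoBLE relation in [FH1, §1.3]. Solving it together with the relation for $(v,u)$ gives
$$T^e(x,u)=g_{uv}(x)+\frac{p}{1+p}c_e(x),\qquad g_{uv}(x)=\frac{T(x,u)-pT(x,v)}{1-p^2}. \tag{5}$$
Harris' inequality gives $g_{uv}\ge0$. Expanding the product shows that
$$\sum_{(u,v)}g_{uv}(x)g_{vu}(y)=(TKT)(x,y). \tag{6}$$

By Russo's formula and BK,
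$$T'(x,y)=\sum_{e=(u,v)}\mathbb P^e(x\leftrightarrow u,\ v\leftrightarrow y,\ u\not\leftrightarrow v)\le\sum_{e=(u,v)}T^e(x,u)T^e(v,y). \tag{7}$$
This gives $T'\le\Delta TDT$. The same argument in $G-e$ bounds $(T^e)'$.

For the lower bound, condition on the cluster $\mathcal C$ of $u$ under $\mathbb P^e$. By BK, the probability that $v$ is joined to $y$ by an open path avoiding the vertices of $\mathcal C$ is at least
$$T^e(v,y)-\sum_{z\in\mathcal C}T^e(v,z)T^e(z,y).$$
So, by the tree-graph inequality, the probability in (7) is at least
$$T^e(x,u)T^e(v,y)-\sum_{w,z}T(x,w)\,T^e(u,w)T^e(w,z)T^e(z,v)\,T(z,y).$$
By (5), the first term is at least $g_{uv}(x)g_{vu}(y)$. Summing over $e$ and using (6) gives $T'\ge TKT-\Delta THT$. Taking row sums gives the lower bound on $\chi'$.

The tree-graph inequality also gives $\sum_xc_e(x)\le\chi\,(T^e)^2(u,v)\le\chi t$. Hence (5) implies
$$\sum_xT^e(x,u)\le\chi\,\frac{1+t}{1+p},$$
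and likewise with $v$ in place of $u$. Sum (7) over $y$ with $x=o$, and use mass transport to move the root from $x$ to $u$. This gives $\chi'\le\kappa(1+t)^2\chi^2$. ∎

Suppose now that $p\le2/3$ and $t\le1/10$. Then $\kappa\ge9\Delta/25$, so
$$\tfrac14\Delta\chi^2\le\chi'\le\Delta\chi^2. \tag{8}$$
We may therefore use $s=\log\chi$ as the time variable. A dot denotes $d/ds$. By (8), $0<\dot p\le4/(\Delta\chi)$.

Take Dirichlet forms in $T'+\Delta THT\ge TKT$. The three terms are as follows.

- The form of $T'$ is that of $(\chi U)'=\chi'(U+\dot U)$.
- The kernel $TKT$ has mass $\kappa\chi^2$, and $K\preceq\kappa I$. So its form is at least that of $\kappa(\chi^2I-T^2)=\kappa\chi^2(2U-U^2)$.
- By (4), the form of $THT$ is at most that of $\chi^2(6tU+3W)$.

Divide by $\chi'$. Using $\kappa\chi^2/\chi'\ge1-2t$, $\Delta\chi^2/\chi'\le4$ and $0\preceq 2U-U^2\preceq2U$, we obtain the Riccati inequality
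$$\dot U\succeq(1-28t)\,U-U^2-12W. \tag{9}$$

## 4. Diagram estimates

In this section $\Delta\ge3$ and $p\le2/\Delta$.

**Lemma 2.** *If $\chi\ge2$, then $p\Delta\ge1/2$ and $L\preceq32U$. For any value of $\chi$, every product $Y$ of $k$ factors from $\{T,D\}$ satisfies $\mathcal E_Y\le4k^2\chi^{k+2}\mathcal E_D$.*

*Proof.* From $T\le I+pAT$ we get $\chi\le1+p\Delta\chi$. So $p\Delta\ge1/2$ when $\chi\ge2$.

Let $d_x$ be the open degree of $x$, and let $\bar f$ be the mean of $f$ on a cluster $\mathcal C$. For an open edge $xy$ of $\mathcal C$, Cauchy–Schwarz gives
$$\frac{(f(x)-f(y))^2}{d_x+d_y}\le\frac{(f(x)-\bar f)^2}{d_x}+\frac{(f(y)-\bar f)^2}{d_y}.$$
Also $\mathcal E_T(f)=\mathbb E\sum_{\mathcal C}|\mathcal C|\sum_{x\in\mathcal C}(f(x)-\bar f)^2$. Therefore
$$\mathcal E_T(f)\ge p\sum_{\{x,y\}\in E}(f(x)-f(y))^2\;\mathbb E\Big[\frac{|\mathcal C(x)|}{d_x+d_y}\,\Big|\,xy\text{ open}\Big].$$
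Given that $xy$ is open, the mean of $|\mathcal C(x)|$ lies in $[\chi,2\chi]$. Given that a specified adjacent edge is also open, it is at most $3\chi$. Hence
$$\mathbb E\big[(d_x+d_y)|\mathcal C(x)|\,\big|\,xy\text{ open}\big]\le4\chi+6p(\Delta-1)\chi\le16\chi.$$
By Cauchy–Schwarz, the conditional mean of $|\mathcal C(x)|/(d_x+d_y)$ is at least $\chi/16$. So $\mathcal E_T\ge p\Delta\chi\,\mathcal E_D/16$, which gives $L\preceq32U$.

For the upper bound, take an open simple path from $x$ to $y$. Then $(f(x)-f(y))^2$ is at most the sum of $(f(u)-f(v))^2$ over all pairs consisting of an edge $(u,v)$ and a vertex of the path. The vertex comes either before or after the edge, so BK gives
$$T(x,y)(f(x)-f(y))^2\le p\sum_{(u,v)}(f(u)-f(v))^2\big[T^2(x,u)T(v,y)+T(x,u)T^2(v,y)\big].$$
Summing over $x,y$ gives $\mathcal E_T\le2p\Delta\chi^3\mathcal E_D\le4\chi^3\mathcal E_D$. Now apply (4). ∎

The next lemma starts the bootstrap.

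**Lemma 3.** *If the degree or the girth is at least $M\ge4$, then*
$$t\le C\chi^6/M,\qquad W\preceq(C\chi^6/M)\,L,\qquad Q\le10^{10}+C\chi^6/M .$$

*Proof.* **Large degree.** The entries of $T-I\le pAT$ are at most $p\chi\le2\chi/M$. So the entries of $T^k-I=(T-I)(I+\dots+T^{k-1})$ are at most $2k\chi^k/M$. This bounds $t$ and $Q$. Off the diagonal,
$$H\le T\odot(TDT)\le(2\chi/M)\,TDT,$$
and Lemma 2 bounds $W$.

**Large girth.** Call a simple path *short* if it has fewer than $M/4$ edges. Each vertex $z$ of an open simple path from $x$ to $y$ witnesses $\{x\leftrightarrow z\}\circ\{z\leftrightarrow y\}$. By BK and Markov's inequality, the probability that $x$ and $y$ are joined by an open simple path that is not short is at most $(4/M)T^2(x,y)$.

Fix $e=(u,v)$ and vertices $w,z$. At least one of the pairs $(u,w),(w,z),(z,v)$ is not joined by any short path in $G-e$. Otherwise $e$ would lie on a cycle of length less than $M$. For that pair, $T^e\le(4/M)T^2$. Thus $t\le12\chi^4/M$. Since the entries of $T$ and $T^2$ are at most $1$ and $\chi$ respectively, we also get
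$$H\le(4/M)\,(T^2DT+\chi\,TDT+TDT^2).$$
Lemma 2 again bounds $W$.

Two vertices are joined by at most one short path. Let $S(x,y)$ be the probability that this path exists and is open. Then $0\le T-S\le(4/M)T^2$, so
$$Q\le\operatorname{tr}S^4+16\chi^5/M.$$
A closed walk made of four short paths spans a tree, so it lifts to a closed walk in the $\Delta$-regular tree $\mathbb T$. Hence $\operatorname{tr}S^4\le\|\mathcal G\|^4$, where $\mathcal G(x,y)=p^{\operatorname{dist}(x,y)}$ is the non-backtracking Green function of $\mathbb T$.

We have $\|A_{\mathbb T}\|=2\sqrt{\Delta-1}$ and $p\sqrt{\Delta-1}\le2\sqrt2/3<1$. A direct computation gives
$$\mathcal G=(1-p^2)\big((1+(\Delta-1)p^2)I-pA_{\mathbb T}\big)^{-1}.$$
So $\|\mathcal G\|\le(1-2\sqrt2/3)^{-2}<310$, and $310^4<10^{10}$. ∎

For large $\chi$, the errors are controlled by the square diagram alone.

**Lemma 4.** *Let $p_0\le p$ with $\chi_0=\chi(p_0)\ge2$, and put $J=\Delta\int_{p_0}^pQ$. Then $t(p)\le t(p_0)+3J$. If (8) holds at $p$, then*
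$$\dot W\preceq\big(96J+384\,Q/\chi+102400\,\chi_0^7/\chi\big)\,U. \tag{10}$$

*Proof.* By Lemma 1 and (3), the derivative of $(T^e)^3(u,v)$ is at most $3\Delta Q$. This gives the first claim.

In the same way, if $Y$ is a product of three $T$'s and two $D$'s, then $Y_p(x,y)\le Y_{p_0}(x,y)+3J$. Hence $T\odot Y_p\le Y_{p_0}+3JT$, and Lemma 2 gives
$$\mathcal E_{T\odot Y}\le100\chi_0^7\,\mathcal E_D+3J\,\mathcal E_T. \tag{11}$$

Put $X=TDT$. Differentiating the three factors in the definition of $H$ gives
$$0\le H'\le\Delta\,\big[X\odot X+2\,T\odot(TDTDT)\big].$$
In $\mathcal E_{X\odot X}$, write one factor as $X(w,z)=\sum_{x,y}T(w,x)D(x,y)T(y,z)$. Split $f(w)-f(z)$ into the three corresponding increments. This gives
$$\mathcal E_{X\odot X}\le3\big[\mathcal E_{T\odot(DTX)}+\mathcal E_{D\odot(TXT)}+\mathcal E_{T\odot(XTD)}\big].$$
By (3), the middle term is at most $Q\,\mathcal E_D$. All other terms are covered by (11), with total multiplicity $3+3+2=8$. So
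$$W'\preceq\Delta\big[24J\chi\,U+(800\chi_0^7+3Q)L\big].$$
Now use $L\preceq32U$ and $\dot p\le4/(\Delta\chi)$. ∎

## 5. A substitute for the infrared bound

**Lemma 5.** *Let $0<\varepsilon\le10^{-3}$ and $\delta=\varepsilon/48$. Let $U_s,W_s\in\mathfrak A$ be self-adjoint and $C^1$ on $[s_1,s_2]$. Suppose that*
$$0\preceq U\preceq I,\qquad0\preceq W\preceq\delta I,\qquad\dot U\succeq(1-\varepsilon)U-U^2-12W,\qquad\dot W\preceq\delta U.$$
*Suppose also that $12W_{s_1}\preceq\varepsilon U_{s_1}$ and $L\preceq32U_{s_1}$. Then the spectral projection $\Pi$ of $U_{s_2}$ onto $[0,31/32]$ satisfies*
$$\operatorname{tr}\Pi\le2\cdot10^4\,q_r,\qquad\text{where } r=10^{-6}e^{(1-2\varepsilon)(s_2-s_1)} .$$

*Proof.* Given $f\in\ell^2(V)$, solve
$$\dot f_s=\tfrac12U_sf_s,\qquad f_{s_2}=f.$$
The linear map $\Phi:f\mapsto f_{s_1}$ belongs to $\mathfrak A$. It is a contraction, because $\|f_s\|$ is nondecreasing in $s$.

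Put $a=\langle f_s,U_sf_s\rangle$ and $b=\langle f_s,W_sf_s\rangle$. The flow is chosen to cancel the term $-U^2$:
$$\dot a=\langle f_s,\dot Uf_s\rangle+\|Uf_s\|^2\ge(1-\varepsilon)a-12b .$$
Since $\|Uf_s\|^2\le a$ and $\|Wf_s\|^2\le\delta b$, we also have
$$\dot b\le\delta a+\langle Uf_s,Wf_s\rangle\le\delta a+\sqrt{\delta ab}\le2\delta a+b/4 .$$
So $\varphi=a-12b/\varepsilon$ satisfies
$$\dot\varphi\ge(\tfrac12-\varepsilon)a-(\tfrac14+\varepsilon)\frac{12b}{\varepsilon}\ge(\tfrac12-\varepsilon)\varphi .$$
As $\varphi(s_1)\ge0$, we get $12b\le\varepsilon a$ throughout. Thus $\dot a\ge(1-2\varepsilon)a$, and
$$a(s)\le e^{-(1-2\varepsilon)(s_2-s)}a(s_2). \tag{12}$$

Now let $f$ lie in the range of $\Pi$, so that $a(s_2)\le\frac{31}{32}\|f\|^2$. Integrating $\|\dot f_s\|\le\frac12\sqrt{a(s)}$ with (12) gives
$$\|f-\Phi f\|\le\frac{\sqrt{31/32}}{1-2\varepsilon}\|f\|\le0.99\,\|f\|.$$
Hence $\|\Phi f\|^2\ge10^{-4}\|f\|^2$. Also, by (12),
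$$r\langle\Phi f,L\Phi f\rangle\le32\,r\,a(s_1)\le32\cdot10^{-6}\|f\|^2.$$
Since $e^{-rL}\succeq I-rL$, it follows that
$$\Pi\Phi^*e^{-rL}\Phi\Pi\succeq\tfrac12\,10^{-4}\,\Pi .$$
The trace of the left side is $\|e^{-rL/2}\Phi\Pi\|_2^2\le\|e^{-rL/2}\|_2^2=q_r$. ∎

## 6. The bootstrap: proof of Theorem 2

**Constants.** Put $\eta=\min\{\alpha-3,1\}/4$. Choose $0<\varepsilon\le10^{-3}$ with $\alpha(1-2\varepsilon)\ge3+2\eta$. Set
$$\delta=\varepsilon/48,\qquad Q_*=2\cdot10^{10},\qquad B_*=10^6B,\qquad F(x)=Q_*x^{1-\eta}+B_*x^4/n .$$
Make the following choices, in order.

1. Choose $\chi_0\ge2$ and $\lambda>0$ with $4Q_*\chi_0^{-\eta}/\eta+2B_*\lambda^3\le\delta/1000$.
2. Set $\chi_1=10^6\chi_0^7/\delta$ and $C_1=B_*10^{6\alpha}\chi_1^\alpha$.
3. Choose $\chi_2\ge\chi_1$ with $Q_*\chi_2^\eta\ge4C_1$.
4. Choose $M$ so large that, whenever $p\le2/\Delta$ and $\chi\le\chi_2$, Lemma 3 gives
$$t\le\delta/4,\qquad Q<Q_*,\qquad12W\preceq\varepsilon L/32. \tag{13}$$

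All these constants depend only on $\alpha$ and $B$.

Let $\mathcal I$ be the interval of parameters with $\chi<\infty$ and $\chi\le\lambda n^{1/3}$. Consider the three conditions
$$p\le2/\Delta,\qquad t\le\delta/2,\qquad Q\le F(\chi). \tag{14}$$
They hold strictly at $p=0$, and all terms are continuous on $\mathcal I$. So it suffices to assume (14) on $[0,p]\subset\mathcal I$ and to prove that all three inequalities are strict at $p$. Under this assumption, (8) and (9) hold on $[0,p]$.

**First condition.** Since $\Delta\le3\kappa$, Lemma 1 gives $\chi'/\chi^2\ge(1-2\delta)\kappa$. Integrating,
$$1>1-\frac1\chi\ge(1-2\delta)\frac{\Delta p}{1+p}\ge\frac35(1-2\delta)\Delta p .$$
Hence $p<2/\Delta$.

If $\chi(p)\le\chi_2$, the other two conditions are strict by (13). So assume $\chi(p)>\chi_2$, and define $p_i$ by $\chi(p_i)=\chi_i$ for $i=0,1,2$.

**Second condition.** On $[p_0,p]$, (8), (14) and the first choice above give
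$$J\le4\int_{\chi_0}^{\chi}\frac{F(x)}{x^2}\,dx\le\frac{\delta}{1000},\qquad\frac Q\chi\le\frac{\delta}{1000}. \tag{15}$$
By Lemma 4, $t(p)\le\delta/4+3\delta/1000<\delta/2$.

**Third condition.** We check the hypotheses of Lemma 5 on $[p_1,p]$.

- By (10), (15) and the choice of $\chi_1$, we have $\dot W\preceq\delta U$.
- Since $t\le\delta/2$, we have $W\preceq\delta I$ and $28t\le\varepsilon$. So (9) gives the bound on $\dot U$.
- The two conditions at $p_1$ follow from Lemma 2 and (13).

At any parameter in $[p_1,p]$, let $\Pi$ be the spectral projection of $T$ onto $[\chi/32,\chi]$. Lemma 5 and (2) give
$$\operatorname{tr}\Pi\le2\cdot10^4B\,\big(10^{6\alpha}\chi_1^{\alpha}\chi^{-3-2\eta}+1/n\big).$$

By Lemma 1, and because $T\succeq0$ and $D\preceq I$,
$$Q'=4\operatorname{tr}(T^3T')\le4\Delta\operatorname{tr}(T^5D)\le4\Delta\operatorname{tr}T^5.$$
The spectral theorem gives $T^5\preceq(\chi/32)T^4+\chi^5\Pi$. Using $\dot p\le4/(\Delta\chi)$, we conclude that
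$$\dot Q\le\tfrac12Q+16\chi^4\operatorname{tr}\Pi\le\tfrac12Q+C_1\chi^{1-2\eta}+B_*\chi^4/n .$$
On the other hand, since $\eta\le1/4$,
$$\frac{d}{ds}F(\chi)\ge\tfrac12F(\chi)+\tfrac14Q_*\chi^{1-\eta}+B_*\chi^4/n .$$
By the choice of $\chi_2$, it follows that $\frac d{ds}(F-Q)\ge\frac12(F-Q)$ on $[p_2,p]$. By (13), $F-Q>0$ at $p_2$. Hence $F-Q>0$ at $p$.

**Conclusion.** We have shown that (14) holds strictly on all of $\mathcal I$, so (8) holds there too. Lemma 1 and (3) give $\nabla'\le3\Delta Q$. Therefore
$$\nabla(p)\le1+12\int_1^{\chi}\frac{F(x)}{x^2}\,dx\le1+\frac{12Q_*}{\eta}+4B_*\lambda^3=:C_* .$$
Each $T(x,y)$ is a supremum of continuous increasing functions of $p$, so it is left-continuous. For infinite $G$, monotone convergence therefore gives $\nabla(p_c)\le C_*$. ∎

## 7. Proof of Theorem 1

Hutchcroft [H2] proved the triangle condition and (1) for every graph whose automorphism group has a nonunimodular transitive subgroup. If $\Gamma=\operatorname{Aut}(G)$ is nonunimodular, this covers both $G$ and $G^{(R)}$. So assume that $\Gamma$ is unimodular. We will verify (2) with $\alpha=13/4$ and an absolute constant $B$.

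We use a theorem of Tessera and Tointon ([TT, Corollary 1.5]; see also [LMTT, §1]). There is an absolute $c_7>0$ such that, if a transitive graph has $\mathrm{vol}(k)<c_7k^7$ for some $k\ge1$, then $\mathrm{vol}(m)=O(m^6)$. So our graph satisfies
$$\mathrm{vol}(k)\ge c\,(k+1)^7\qquad\text{for all }k\ge0. \tag{16}$$

Call an invariant kernel $Z\ge0$ a *step* if it has mass one and is supported on pairs at distance at most one in $G$. The next lemma is a form of the averaging argument of Coulhon and Saloff-Coste [CS].

**Lemma 6.** *Let $\tilde L\in\mathfrak A$ be positive semidefinite. Suppose that $\mathcal E_Z(f)\le4\vartheta\langle f,\tilde Lf\rangle$ for every step $Z$ and every $f$. Then $\operatorname{tr}e^{-r\tilde L}\le C(\vartheta/r)^{7/2}$.*

*Proof.* Let $Y(x,y)=\mathbf 1(\operatorname{dist}(x,y)\le k)/\mathrm{vol}(k)$. For each such pair, choose a uniform geodesic $\gamma$ from $x$ to $y$, and let it stay at $y$ after arrival. By mass transport, each kernel
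$$Z_i(u,v)=\sum_{x,y}Y(x,y)\,\mathbb P(\gamma_{i-1}=u,\ \gamma_i=v)$$
is a step. Cauchy–Schwarz gives
$$\mathcal E_Y(f)\le k\sum_{i=1}^k\mathcal E_{Z_i}(f)\le4\vartheta k^2\langle f,\tilde Lf\rangle.$$

Let $P_\xi$ be the spectral projection of $\tilde L$ onto $[0,\xi]$, and take $k=\lfloor(8\vartheta\xi)^{-1/2}\rfloor$. On the range of $P_\xi$ we have $\langle f,Yf\rangle\ge\|f\|^2/2$, hence $\|Yf\|\ge\|f\|/2$. By (16),
$$\operatorname{tr}P_\xi\le4\|YP_\xi\|_2^2\le4\|Y\|_2^2=4/\mathrm{vol}(k)\le C(\vartheta\xi)^{7/2}.$$
Now use $\operatorname{tr}e^{-r\tilde L}=\int_0^\infty re^{-r\xi}\operatorname{tr}P_\xi\,d\xi$. ∎

We claim that, for the graph considered in either part of Theorem 1, there is $\vartheta\ge1$ such that
$$q_r\le C\min\big\{(\vartheta/r)^{7/2},\ e^{-0.03r}+\vartheta^{-46}\big\}. \tag{17}$$
Use the first bound for $r\ge\vartheta^{14}$ and the second for $r\le\vartheta^{14}$. This gives $q_r\le Br^{-13/4}$ with $B$ absolute. Since $G^{(R)}$ has degree at least $R$, Theorem 2 then gives both parts. It remains to prove (17).

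**Large girth.** Here $\Delta\ge3$, and we take $\vartheta=\Delta$. Every step satisfies $Z\le A$ off the diagonal, so $\mathcal E_Z\le\Delta\mathcal E_D$. Lemma 6 gives the first bound.

Put $\rho=2\sqrt{\Delta-1}/\Delta$. Then $\rho/0.97\le\Delta^{-c}$ for all $\Delta\ge3$. If $2k$ is less than the girth, closed walks of length $2k$ lift to closed walks in the tree, so $\operatorname{tr}D^{2k}\le\rho^{2k}$. For $\xi\in[-1,1]$ we have
$$e^{-r(1-\xi)}\le e^{-0.03r}+(\xi/0.97)^{2k}.$$
Therefore $q_r\le e^{-0.03r}+\Delta^{-2ck}$. Once the girth exceeds an absolute constant, we can take $2ck\ge46$.

**Spread-out graphs.** Take $\vartheta=\mathrm{vol}(R)/\mathrm{vol}(R-1)$. Let $\tilde\Delta=\mathrm{vol}(R)-1$ and $\tilde L$ be the degree and Laplacian of $G^{(R)}$. Put
$$h(x)=\sum_{z:\,\operatorname{dist}(x,z)\le R}(f(x)-f(z))^2,\qquad\text{so that}\qquad\sum_xh(x)=2\tilde\Delta\langle f,\tilde Lf\rangle.$$
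If $x,y$ are neighbours in $G$, averaging over all $z$ within distance $R-1$ of $x$ gives
$$(f(x)-f(y))^2\le\frac{2\,(h(x)+h(y))}{\mathrm{vol}(R-1)} .$$
Hence $\mathcal E_Z(f)\le4\vartheta\langle f,\tilde Lf\rangle$ for every step $Z$. Lemma 6 gives the first bound.

For the second bound we use Ruzsa's covering argument. Let $0\le j\le R-1$. Choose a maximal family of disjoint balls of radius $j$ with centres within distance $R-1-j$ of $o$. There are at most $\mathrm{vol}(R-1)/\mathrm{vol}(j)$ of them. The concentric balls of radius $3j+1$ cover the ball of radius $R$ about $o$. Hence
$$\mathrm{vol}(3j+1)\ge\vartheta\,\mathrm{vol}(j).$$
Iterating from $j=0$ gives $\mathrm{vol}(R)\ge\vartheta^{46}$ when $R\ge3^{46}$. After one or more jumps, the walk on $G^{(R)}$ is at $o$ with probability at most $1/\tilde\Delta$. So
$$q_r\le e^{-r}+1/\tilde\Delta\le e^{-r}+2\vartheta^{-46}.$$
This proves (17), and with it Theorem 1. ∎

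## 8. Proof of Theorem 3

We combine Theorem 2 with moment arguments as in [BCHSS]. For large $n$ we have $1/2\le\Delta p_*\le2$. Integrating (8) gives, for $0\le a\le n^{1/3}$,
$$\frac{n^{1/3}}{1/\lambda+2a}\le\chi\big(p_*(1-an^{-1/3})\big)\le\frac{n^{1/3}}{1/\lambda+a/8}. \tag{18}$$
The tree-graph inequality gives $\mathbb E|\mathcal C(o)|^2\le\chi^3$, so $\mathbb E|\mathcal C_1|^3\le n\chi^3$. Together with (18), this settles the case $a_n\to-\infty$.

For bounded $a_n$ we use an inequality of Hutchcroft [H3, §1.2], obtained by the entropy method of Dewan and Muirhead. On a connected transitive graph, for $0<p_1\le p_2<1$ and $\beta_i=-\Delta\log(1-p_i)$,
$$\mathbb P_{p_2}(|\mathcal C(o)|\ge k)\le\Big(\frac2k+\frac{4(\beta_2-\beta_1)^2}{\beta_1}\Big)\chi(p_1).$$
If $\chi(p_1)\ge2$ and $p_2\le3/4$, then $\beta_1\ge1/2$ and this gives
$$\mathbb P_{p_2}(|\mathcal C(o)|\ge k)\le\big(2/k+128\Delta^2(p_2-p_1)^2\big)\chi(p_1). \tag{19}$$

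**Upper bound.** Fix $a\ge\sup_n|a_n|$ and $b\ge1$. Take $p_1=p_*$, $p_2=p_*(1+an^{-1/3})$ and $k=\lceil bn^{2/3}\rceil$. Then
$$\mathbb P_{p_2}(|\mathcal C_1|\ge k)\le\frac nk\,\mathbb P_{p_2}(|\mathcal C(o)|\ge k)\le\frac{C\lambda(1+a^2)}{b}.$$
By monotonicity in $p$, the variables $n^{-2/3}|\mathcal C_1|$ are tight.

**Lower bound.** Fix $0<\xi<\lambda$, and choose $\bar p$ with $\chi:=\chi(\bar p)=\xi n^{1/3}$. For $4\le k\le\chi^2$, choose $p_1$ with $\chi(p_1)=\sqrt k$. By (8), $\Delta(\bar p-p_1)\le4/\sqrt k$. So (19) gives
$$\mathbb P_{\bar p}(|\mathcal C(o)|\ge k)\le C/\sqrt k,$$
and this is trivial for $k<4$.

Summing over $k$ shows that, for a small absolute $c$, clusters of size less than $c\chi^2$ contribute at most $\chi/2$ to $\mathbb E|\mathcal C(o)|$. By Cauchy–Schwarz and $\mathbb E|\mathcal C(o)|^2\le\chi^3$,
$$\mathbb P_{\bar p}(|\mathcal C(o)|\ge c\chi^2)\ge\frac1{4\chi}.$$
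Let $Z$ count the vertices in clusters of size at least $c\chi^2$. Then $\mathbb EZ\ge n/(4\chi)$. Splitting pairs of vertices according to whether they are connected, BK gives $\operatorname{Var}Z\le n\chi$. By Chebyshev's inequality,
$$\mathbb P_{\bar p}\big(|\mathcal C_1|\ge c\xi^2n^{2/3}\big)\ge1-16\xi^3 .$$
By (18), $\bar p\le p_*(1-an^{-1/3})$ once $\xi$ is small enough. Monotonicity in $p$ and $\xi\downarrow0$ now show that $n^{2/3}/|\mathcal C_1|$ is tight. ∎
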